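\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\P{{\bf P}}
\def\O{{\mathcal O}}
\def\A{{\mathcal A}}
\def\I{{\mathcal I}}
\def\F{{\mathcal F}}
\def\ga{{\mathfrak a}}
\def\gm{{\mathfrak m}}
\def\sExt{{\mathcal E}xt}
\def\sHom{{\mathcal H}om}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title[Projections and the regularity of singular varieties]
{Fibers of Projections and the regularity of singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Eisenbud--Goto regularity bound, up to an additive constant
independent of the degree, for all projective varieties in characteristic
zero whose singularities are rational, or just Cohen--Macaulay and Du Bois,
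outside a finite set. For varieties with arbitrary isolated singularities
the constant depends only on the dimension. The proof rests on a bound for
the fibers of a generic projection of a singular variety, and on an
argument showing that any finite number of fibers may be ignored.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\P^r$ be a nondegenerate variety of dimension $n$, degree $d$
and codimension $e$, defined over an algebraically closed field $k$ of
characteristic zero. Eisenbud and Goto \cite{EG} conjectured that the
Castelnuovo--Mumford regularity of $X$ satisfies
$$
\reg X\leq d-e+1.
$$
In this paper we use generic projections to prove this inequality up to an
additive constant, in every dimension, for a large class of singular
varieties.

The conjecture is a theorem of Gruson, Lazarsfeld and Peskine for curves
\cite{GLP}, and of Lazarsfeld for smooth surfaces \cite{Laz}. Lazarsfeld
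projects $X$ to $\P^{n+1}$, and his method needs control of the fibers.
Using Mather's description of these fibers \cite{Mather}, Kwak \cite{Kwak}
and Chiantini, Chiarli and Greco \cite{CCG} obtained bounds of the form
$d-e+\text{constant}$ for smooth varieties of dimension up to $14$. In the
published bounds for smooth varieties of arbitrary dimension
\cite{BM,BEL,KP}, the degree is multiplied by a factor of about
$\min\{n,e\}$ or more. Beheshti and Eisenbud \cite{BE1,BE2} proposed to
remove this factor through a study of the fibers. They conjectured a bound
on the regularity of the fibers, and noted that it would give the
Eisenbud--Goto inequality for smooth varieties up to a constant depending
on $n$ and $r$.

For singular varieties some hypothesis is needed. McCullough and Peeva
\cite{MP} showed that no polynomial in $d$ bounds the regularity, and Choe
\cite{Choe} found threefolds in $\P^5$ whose regularity grows at least
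quadratically with $d$. This raised the question of which singularities
are compatible with a bound of Eisenbud--Goto type. Niu \cite{Niu} proved
the conjecture for normal surfaces with rational, Gorenstein elliptic or
log canonical singularities, and Niu and Park \cite{NP} proved that
$\reg X\leq d-e+2$ for threefolds with rational singularities. In higher
dimensions there are the bounds of Chardin and Ulrich \cite{CU} in terms of
defining equations, under a local complete intersection hypothesis, and a
bound of Moraga, Park and Song \cite{MPS} for the regularity of $\O_X$ when
$X$ is normal with isolated ${\bf Q}$-Gorenstein singularities.

Our main result is the following.

\begin{theorem}\label{main}
Let $X\subset\P^r$ be a nondegenerate projective variety of dimension $n$,
degree $d$ and codimension $e$. Suppose that, outside a finite set, $X$ is
Cohen--Macaulay and Du Bois and has multiplicity at most $\mu$. Then
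$$
\reg X\leq d-e+2(n+1)^{2n}\mu^2.
$$
If moreover the singularities of $X$ are rational outside a finite set, then
$$
\reg X\leq d-e+2(n+1)^{n+2}\mu.
$$
\end{theorem}

Nothing is assumed at the points of the finite set. They need not be normal
or Cohen--Macaulay, and neither their number nor their multiplicities enter
the bound.

Rational singularities are Cohen--Macaulay and Du Bois \cite{Kov}, and so
are Cohen--Macaulay log canonical singularities \cite{KK}. A Du Bois point
of $X$ has multiplicity at most $\binom rn$; this is due to Huneke and
Watanabe \cite{HW} in the rational case and to S.~G.~Park \cite{Park} in
general. Thus the theorem has two immediate consequences.

\begin{corollary}\label{two cases}
\begin{enumerate}
\item If $X$ has isolated singularities, then
$$\reg X\leq d-e+2(n+1)^{n+2}.$$
\item There is a constant $C(r)$ such that $\reg X\leq d+C(r)$ for every
variety $X\subset\P^r$ that has rational singularities, or more generally is
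Cohen--Macaulay and Du Bois, outside a finite set.
\end{enumerate}
\end{corollary}

In low dimensions the method gives much smaller constants. For instance,
the bound $d-e+2$ holds for every threefold with isolated singularities
(Corollary \ref{threefolds}).

The coefficient of $d$ in these statements is optimal. A smooth divisor of
type $(t,1)$ on $\P^1\times\P^n\subset\P^{2n+1}$ has degree $t+n$ and has
$t$-secant lines, so its regularity is at least $d-n$. Nor can the finite
set in Theorem \ref{main} be replaced by a curve: among the surfaces in
$\P^4$ constructed by Han and Kwak \cite{HK} there is one of degree $26085$
and regularity at least $38800$. We do not prove the conjectured inequality
itself, even for smooth varieties.

The proof has two new ingredients, both obtained by differentiating with
respect to the center of projection. The first extends the ideas of Mather
and of Beheshti and Eisenbud to varieties with arbitrary singularities
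(Theorem \ref{exponents}). It yields:

\begin{theorem}\label{length}
Let $X\subset\P^r$ be a projective variety of dimension $n$, and let
$\pi:X\to\P^{n+c}$ be a general linear projection, with $c\geq1$. If $X$ is
Cohen--Macaulay of multiplicity at most $\mu$ at the points of a fiber $Z$,
then
$$
\deg Z\leq\mu\Big(\frac nc+1\Big)^n.
$$
\end{theorem}

This says nothing about the fibers through the exceptional points of
Theorem \ref{main}, and these can be arbitrarily large. The second
ingredient, Proposition \ref{finite}, shows that Lazarsfeld's method does
not need to control a finite number of fibers.

\section{Notation}

Varieties are reduced and irreducible. We write $\omega_X$ for the
dualizing sheaf of $X$, and $\reg X$ for the regularity of the ideal sheaf
$\I_X$. The integral closure of an ideal $J$ is denoted by $\overline J$.

It is convenient to place the center of projection at the generic point of
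the Grassmannian. Fix $c\geq1$ with $N:=n+c\leq r$, and choose homogeneous
coordinates $u_0,\dots,u_N,y_1,\dots,y_{r-N}$ on $\P^r$. Let $K$ be an
algebraic closure of the field $k(\lambda_{ij})$, where the $\lambda_{ij}$
are indeterminates, $0\leq i\leq N$ and $1\leq j\leq r-N$. Set
$$
x_i=u_i+\sum_j\lambda_{ij}y_j,\qquad S=K[u,y]=K[x,y].
$$
The hypotheses and conclusions of Theorem \ref{main} are unchanged by an
extension of algebraically closed fields. From now on we regard $X$ as a
variety over $K$ whose homogeneous ideal $I\subset S$ is generated by
elements of $k[u,y]$. The linear space $\Sigma$ defined by $x_0,\dots,x_N$
misses $X$, and we call the finite morphism
$$
\pi=(x_0:\cdots:x_N):X\to\P^N
$$
the \emph{generic projection}. Its fibers are taken over closed points.

The derivation $\partial/\partial\lambda_{ij}$ extends uniquely to a
derivation $\partial_{ij}$ of $K$. Let $D_{ij}$ be the derivation of $S$
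that applies $\partial_{ij}$ to the coefficients of a polynomial in $u$ and
$y$. Then
\begin{equation}\label{derivations}
D_{ij}(I)\subset I,\qquad D_{ij}x_l=\delta_{il}\,y_j,\qquad D_{ij}y_l=0.
\end{equation}

\section{Fibers Through Singular Points}

Let $Z$ be a fiber of $\pi$. For $z\in Z$, let $\gm_z$ be the maximal ideal
of $\O_{X,z}$, let $J_z\subset\gm_z$ be the ideal of $Z$, and set
$$
t_z=\min\{\,t\mid \gm_z^t\subset\overline{J_z}\,\}.
$$

\begin{theorem}\label{exponents}
Let $X$ be any projective variety of dimension $n\geq 1$. Every fiber $Z$ of
the generic projection $\pi:X\to\P^{n+c}$ satisfies
$$
\sum_{z\in Z}t_z\leq\frac nc+1.
$$
\end{theorem}

This includes Mather's bound on the number of points in a fiber. The proof
adapts that of \cite[Theorem 3.1]{BE2}, where the mobility of $\Sigma$
forces a certain quotient of $\O_Z^{n+c}$ to be spanned by constant vectors.
We build such a quotient from arcs on $X$, so that smoothness is not needed.

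\begin{proof}
After renumbering the $x_i$ we may assume that $Z$ lies over the point
$(1:p_1:\cdots:p_N)$. Put $p=(p_1,\dots,p_N)$, and let $w$ be the vector of
linear forms $w_i=x_i-p_ix_0$, $1\leq i\leq N$. These forms cut out $Z$ on
$X$, so the $K$-algebra $\O_Z$ is generated by the functions $y_j/x_0$.

Fix $z\in Z$. Since $\gm_z^{t_z-1}\not\subset\overline{J_z}$, the
normalized blowup of $J_z$ has an exceptional prime divisor along which
$\gm_z$ and $J_z$ vanish to orders $\alpha_z>0$ and $\beta_z$ with
$$
(t_z-1)\alpha_z<\beta_z.
$$
A formal arc transverse to this divisor at a general point gives a local
$K$-algebra map $\O_{X,z}\to K[[\tau]]$ under which $\gm_z$ and $J_z$
generate $(\tau^{\alpha_z})$ and $(\tau^{\beta_z})$. Let
$\gamma\in K[[\tau]]^{r+1}$ be the vector of $(u,y)$-coordinates of this
arc, scaled so that $x_0(\gamma)=1$.

Let $\partial_{ij}$ act on power series through their coefficients. For
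$f\in S$ we have the chain rule
\begin{equation}\label{chain}
\partial_{ij}\big(f(\gamma)\big)=(D_{ij}f)(\gamma)
+df_\gamma(\partial_{ij}\gamma).
\end{equation}
In the rest of the proof we use only indices $i\geq1$.

We claim that the vectors $\partial_{ij}\gamma$ span a space of dimension
at most $n$ over $K((\tau))$. Let $X'\subset X$ be the smallest subvariety
defined over $k$ whose affine cone contains $\gamma$. The singular locus of
$X'$ is defined over $k$, so $\gamma$ is a smooth $K((\tau))$-point of this
cone, and the tangent space $T$ at $\gamma$ has dimension at most $n+1$.
Applying \eqref{chain} to the equations of $X'$ over $k$ shows that
$\partial_{ij}\gamma\in T$. Applying it to $x_0$ shows that
$x_0(\partial_{ij}\gamma)=0$. Since $\gamma\in T$ and $x_0(\gamma)=1$, the
claim follows.

The vectors $w(\partial_{ij}\gamma)$ therefore lie in a direct summand of
$K[[\tau]]^N$ of rank $n$. Choose a surjection of $K[[\tau]]$-modules
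$$
\xi_z:K[[\tau]]^N\to K[[\tau]]^c
$$
that kills all of them. Let $\epsilon_1,\dots,\epsilon_N$ be the standard
basis of $K^N$. We have $w(\gamma)\equiv0\pmod{\tau^{\beta_z}}$ and
$D_{ij}w=y_j\epsilon_i-x_0\,\partial_{ij}p$. Applying \eqref{chain} to $w$,
and then applying $\xi_z$, we get
\begin{equation}\label{congruence}
\xi_z\big(y_j(\gamma)\,\epsilon_i\big)\equiv\xi_z(\partial_{ij}p)
\pmod{\tau^{\beta_z}}.
\end{equation}
The vector $\partial_{ij}p\in K^N$ does not depend on $z$.

The arcs make
$$
Q=\bigoplus_{z\in Z}\big(K[[\tau]]/(\tau^{\beta_z})\big)^c
$$
into an $\O_Z$-module, and the $\xi_z$ define an $\O_Z$-linear map
$\xi:\O_Z^N\to Q$. By \eqref{congruence} the subspace $\xi(K^N)$ is stable
under multiplication by each $y_j/x_0$. It is thus a submodule, so
$$
\xi(K^N)=\xi(\O_Z^N)=\bigoplus_{z\in Z}\xi(\O_{Z,z}^N).
$$

It remains to estimate each summand. Choose $h\in\gm_z$ of order $\alpha_z$
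on the arc, and choose $v_1,\dots,v_c\in K^N$ such that the $\xi_z(v_l)$
form a basis of $K[[\tau]]^c$. Because $(t_z-1)\alpha_z<\beta_z$, the
elements $h^s\xi_z(v_l)$ with $0\leq s<t_z$ and $1\leq l\leq c$ are linearly
independent over $K$ modulo $\tau^{\beta_z}$. Hence
$c\sum_z t_z\leq\dim\xi(K^N)\leq n+c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{length}]
Suppose first that $\pi$ is the generic projection. Since $\O_{X,z}$ is
Cohen--Macaulay, the colength of $J_z$ is at most its Hilbert--Samuel
multiplicity. Multiplicity depends only on the integral closure, so
$$
\deg Z\leq\sum_z\mult(J_z)\leq\sum_z\mult(\gm_z^{t_z})
\leq\mu\sum_zt_z^n\leq\mu\Big(\frac nc+1\Big)^n.
$$
The centers for which some fiber violates the theorem form a constructible
subset of the Grassmannian. It does not contain the generic point, so it is
not dense.
\end{proof}

For rational singularities we can also bound the regularity of the fibers,
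by using the Brian\c con--Skoda theorem as in \cite{NP}.

\begin{corollary}\label{rational fibers}
If $X$ has rational singularities at the points of a fiber $Z$ of the
generic projection to $\P^{n+1}$, then $Z$ imposes independent conditions
on forms of degree $n(n+1)$.
\end{corollary}

\begin{proof}
By a theorem of Lipman and Teissier \cite{LT}, every ideal $J$ in the local
ring of an $n$-dimensional rational singularity satisfies
$\overline{J^n}\subset J$. Thus $\gm_z^{nt_z}\subset J_z$. A finite scheme
whose local rings are killed by the powers $\gm_z^{b_z}$ imposes independent
conditions on forms of degree at least $\sum b_z-1$
\cite[Theorem 2.2]{Niu}, and here $\sum nt_z\leq n(n+1)$.
\end{proof}

\section{Ignoring Finitely Many Fibers}

In this section $X$ is again arbitrary. Set $\A=\pi_*\O_X$. A form of degree
$j$ on $\P^r$ defines a map $\O_{\P^N}(-j)\to\A$. Let $\A_j\subset\A$ be the
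sum of the images of the maps defined by the monomials in $y$ of degree at
most $j$. Since $\pi$ is finite, $\A_j=\A$ for large $j$.

\begin{proposition}\label{finite}
Let $a,b\geq0$, and let $\ga\subset\O_{\P^N}$ be an $a$-regular ideal sheaf
of finite colength. Suppose that $\A'$ is a coherent subsheaf of $\A$ with
$$
\ga\A\subset\A'\subset\A_b.
$$
Then for $m=a+b$ the natural map $S_m\to H^0\big((\A/\A')(m)\big)$ is
surjective.
\end{proposition}

Generating $\A/\A'$ may require monomials in $y$ of degree much larger than
$b$. The point is that each additional degree in $y$ saves a degree in $x$.

To make this precise, let $W_j$ be the space of forms of degree $j$ in $y$.
Write each $f\in S$ as $\sum f_j$ with $f_j\in K[x]\otimes W_j$, and set
$$
L_j=\{\,f_j\mid f=f_0+\cdots+f_j\in I\,\}\subset K[x]\otimes W_j.
$$
This is a graded $K[x]$-module, and $\A_j/\A_{j-1}$ is the sheaf associated
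to $(K[x]\otimes W_j)/L_j$. For a projection from a point the $L_j$ are
Green's partial elimination ideals. The next lemma is a variant of Galligo's
theorem that generic initial ideals are Borel-fixed (see \cite{Green} for
both).

\begin{lemma}\label{borel}
For all $i$, $l$ and $j$, the operator $y_l\,\partial/\partial x_i$ carries
$L_j$ into $L_{j+1}$.
\end{lemma}

\begin{proof}
Let $f=f_0+\cdots+f_j\in I$. By \eqref{derivations}, the ideal $I$ contains
$$
D_{il}f=f'+y_l\frac{\partial f}{\partial x_i},
$$
where $f'$ is obtained by applying $\partial_{il}$ to the coefficients of
$f$ as a polynomial in $x$ and $y$. Since $f'$ has degree at most $j$ in
$y$, the polynomial $D_{il}f$ has degree at most $j+1$ in $y$, and its part
of degree $j+1$ is $y_l\,\partial f_j/\partial x_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
The conclusion of Lemma \ref{borel} is preserved by linear changes of the
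variables $x$ over $K$. After such a change we may assume that $x_0$
vanishes at no point of the support of $\O_{\P^N}/\ga$. Put $x_0=1$. Let
$R=K[x_1,\dots,x_N]$, and let $R_{\leq t}$ be the space of polynomials of
degree at most $t$, which is zero if $t<0$. Write $\ga^\circ\subset R$ and
$L_j^\circ\subset R\otimes W_j$ for the dehomogenizations of $\ga$ and
$L_j$. Since $H^1(\ga(a-1))=0$, we have
\begin{equation}\label{interpolation}
R=R_{\leq a-1}+\ga^\circ.
\end{equation}

The sheaf $\A/\A'$ has finite length and is supported in this affine chart.
It has a filtration with quotients $\A_b/\A'$ and $\A_j/\A_{j-1}$ for $j>b$.
Elements of $R_{\leq m-j}\otimes W_j$ homogenize to forms of degree $m$, and
these give sections of $\A_j(m)$. So it suffices to span each quotient by
such elements.

The $R$-module $\A_b/\A'$ is generated by $W_0,\dots,W_b$ and is killed by
$\ga^\circ$. By \eqref{interpolation} it is spanned by the spaces
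$R_{\leq m-j}\otimes W_j$ with $j\leq b$. For the other quotients we must
show that
\begin{equation}\label{layers}
R\otimes W_j=R_{\leq m-j}\otimes W_j+L_j^\circ\qquad\text{for all }j>b.
\end{equation}
When $j=b+1$ this follows from \eqref{interpolation}, because $m-j=a-1$ and
$\ga$ kills $\A_{b+1}/\A_b$.

Assume \eqref{layers} for some $j$. The space $R\otimes W_{j+1}$ is spanned
by products $fy_lv$ with $f\in R$ and $v\in W_j$. As the characteristic is
zero, we can choose $g\in R$ with $\partial g/\partial x_1=f$. Write
$gv=h+q$ with $h\in R_{\leq m-j}\otimes W_j$ and $q\in L_j^\circ$. Then
$$
fy_lv=y_l\frac{\partial h}{\partial x_1}+y_l\frac{\partial q}{\partial x_1}.
$$
The first term lies in $R_{\leq m-j-1}\otimes W_{j+1}$. The second lies in
$L_{j+1}^\circ$ by Lemma \ref{borel}, since $\partial/\partial x_1$ commutes
with setting $x_0=1$. This proves \eqref{layers} for $j+1$.
\end{proof}

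\section{A Regularity Theorem}

We now take $c=1$. Theorem \ref{main} will be deduced from the following
more precise statement.

\begin{theorem}\label{technical}
Let $X\subset\P^r$ be a nondegenerate variety of dimension $n\geq2$, degree
$d$ and codimension $e\geq2$ that is Cohen--Macaulay and Du Bois outside a
finite set. Suppose that all but finitely many fibers of the generic
projection $\pi:X\to\P^{n+1}$ have degree at most $\ell$ and impose
independent conditions on forms of degree $b$, where $b\geq2$. Then
$$
\reg X\leq d-e+b+(b-2)(\ell+n).
$$
\end{theorem}

The Du Bois hypothesis enters only through the following form of Kodaira
vanishing.

\begin{lemma}\label{kodaira}
If $e\geq 2$ and $X$ is Du Bois outside a finite set, then
$H^i(\omega_X(j))=0$ for all $i>0$ and $j>0$.
\end{lemma}

\begin{proof}
Let $f:P\to\P^r$ be a projective log resolution of $\I_X$ that is an
isomorphism outside $X$, and let $B$ be the reduced preimage of $X$. By
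Schwede's criterion \cite{Schwede}, the map $\O_X\to Rf_*\O_B$ is a
quasi-isomorphism on the Du Bois locus. Applying Grothendieck duality and
taking cohomology in degree $-n$, we get a map
$$
R^{e-1}f_*\omega_B\to\omega_X
$$
that is an isomorphism outside a finite set. Such a map is surjective on
the higher cohomology of every twist.

Since $R^qf_*\omega_P=0$ for $q>0$, the source is isomorphic to
$R^{e-1}f_*\omega_P(B)$. The vanishing theorem of Koll\'ar, Ambro and Fujino
\cite[Theorem 6.3]{Fujino} says that, for a simple normal crossing divisor
$B$ on a smooth projective variety $P$, the sheaves $R^qf_*\omega_P(B)$ have
no higher cohomology after twisting by an ample line bundle.
\end{proof}

The next result is Lazarsfeld's construction \cite{Laz}, with general
generators as in \cite{CCG}, carried out for a sheaf that need not be
locally free. It also produces the ideal $\ga$ required in Proposition
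\ref{finite}.

\begin{proposition}\label{construction}
Under the hypotheses of Theorem \ref{technical}, set
$$
a=d-e-1+(b-2)(\ell+n),\qquad
F=\O\oplus\O(-1)^{e-1}\oplus\O(-b)^{\ell+n},
$$
where $\O=\O_{\P^{n+1}}$. Let $F\to\A$ be the map defined by
$1,y_1,\dots,y_{e-1}$ and $\ell+n$ general forms of degree $b$. Denote its
kernel by $E$ and its image by $\A'$. Then
\begin{enumerate}
\item $E$ is $(a+2)$-regular;
\item there is an $a$-regular ideal sheaf $\ga\subset\O$ of finite colength
such that $\ga\A\subset\A'$.
\end{enumerate}
\end{proposition}

\begin{proof}
For all but finitely many $p\in\pi(X)$, the forms of degree $b$ map onto the
fiber of $\A(b)$ at $p$, a vector space of dimension at most $\ell$. The
$(\ell+n)$-tuples of forms that fail to span it have codimension at least
$n+1$. As $\dim\pi(X)=n$, a general tuple spans at all these points, and so
$\A/\A'$ has finite length.

Outside a finite set $\A'=\A$ is Cohen--Macaulay of codimension one, so $E$
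is locally free there. Since $\A'\subset\A$ has no associated point of
codimension greater than one, $E$ is reflexive. Its rank is
$\rho=e+\ell+n$, and $c_1(E)=c_1(F)-d$. Thus the sheaf
$$
G=E^*(-2)
$$
has first Chern class $d+(e-1)+b(\ell+n)-2\rho=a$.

We first show that $G$ is $0$-regular. Because $n+1\geq3$ and $\A/\A'$ has
finite length, duality for the finite map $\pi$ gives
$$
\sExt^1(\A',\O)=\sExt^1(\A,\O)=\pi_*\omega_X(n+2).
$$
Dualizing $0\to E\to F\to\A'\to0$, we therefore get
$$
0\to F^*(-2)\to G\to\pi_*\omega_X(n)\to0.
$$
By Lemma \ref{kodaira}, $H^i(G(-i))=0$ for $1\leq i\leq n-1$. The group
$H^{n+1}(G(-n-1))$ is dual to $\Hom(E^*,\O(1))=H^0(E(1))$. Since $b\geq2$,
this is the space of linear forms vanishing on $X$, which is zero. For $i=n$
we use the exact sequence
$$
0\to H^n(G(-n))\to H^n(\omega_X)\to H^{n+1}(F^*(-n-2))\to H^{n+1}(G(-n)).
$$
The last three terms are dual to $\Hom(\omega_X,\omega_X)$, $H^0(F)$ and
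$H^0(E)$. The first of these is $K$, because $\omega_X$ is torsion free of
rank one on the projective variety $X$. The second is $K$ and the third is
zero. Hence $H^n(G(-n))=0$, and $G$ is $0$-regular.

Next, if $\F$ is any $0$-regular sheaf, then so is $\F\otimes G$. Indeed,
$\F$ has a resolution whose $j$-th term is a sum of copies of $\O(-j)$. After
tensoring with $G$, the higher homology sheaves have finite support, and so
have no higher cohomology. The vanishing of $H^i(\F\otimes G(-i))$ for $i>0$
then follows from that of the groups $H^{i+j}(G(-i-j))$, $j\geq 0$. Thus the
tensor powers of $G$ are $0$-regular, and so are their direct summands
$\bigwedge^jG$.

The double dual of $\bigwedge^\rho G$ is $\O(a)$, so there are natural maps
$$
\textstyle\bigwedge^\rho G\to\O(a),\qquad
\bigwedge^{\rho-1}G\to\sHom(G,\O(a))=E(a+2).
$$
Both are isomorphisms outside a finite set. It follows that $E(a+2)$ is
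$0$-regular, which is (1). It also follows that the image of the first map
is $\ga(a)$ for an $a$-regular ideal $\ga$ of finite colength.

We must show that $\ga$ kills $\A/\A'$. Work in the local ring of a point
$p$, where we may ignore twists. The ideal $\ga_p$ is generated by the
images $\delta$ of elements $g_1\wedge\cdots\wedge g_\rho$ with
$g_i\in G_p$. The $g_i$ define a map $E_p\to\O_p^\rho$. Their
$(\rho-1)$-fold products, with suitable signs, define a map
$\O_p^\rho\to E_p$. By Cramer's rule the composite is multiplication by
$\delta$ at the generic point, and hence on the torsion free module $E_p$.
Since $n+1\geq3$, the local cohomology module $H^2_p(\O)$ is zero, so
$\delta$ kills $H^2_p(E)$. On the other hand, $H^0_p(\A)=0$ and
$H^1_p(F)=0$, so there are inclusions
$$
(\A/\A')_p\hookrightarrow H^1_p(\A')\hookrightarrow H^2_p(E).
$$
This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{technical}]
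Keep the notation of Proposition \ref{construction}, and note that $a\geq0$
because $d\geq e+1$. Set $m=a+b$. We have to show that $\I_X$ is
$(m+1)$-regular, or equivalently that $H^i(\O_X(m-i))=0$ for
$1\leq i\leq n$ and that $S_m\to H^0(\O_X(m))$ is surjective.

For $1\leq i\leq n$, the group $H^i(\O_X(m-i))=H^i(\A(m-i))$ is a quotient
of $H^i(\A'(m-i))$, which injects into $H^{i+1}(E(m-i))$. The last group
vanishes because $E$ is $(m+1)$-regular.

For the same reason $H^1(E(m))=0$. Every section of $\A'(m)$ thus lifts to
$F(m)$, and so is the restriction of a form of degree $m$. Since
$\ga\A\subset\A'\subset\A_b$, Proposition \ref{finite} shows that $S_m$ maps
onto $H^0((\A/\A')(m))$. Together these two facts show that $S_m$ maps onto
$H^0(\A(m))=H^0(\O_X(m))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The case $e\leq1$ is trivial, and the case $n=1$ is covered by \cite{GLP}.
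Suppose that $n\geq2$ and $e\geq2$. Only finitely many fibers of the generic
projection to $\P^{n+1}$ meet the exceptional finite set. By Theorem
\ref{length}, which we proved for the generic projection, the others have
degree at most
$$
\ell=(n+1)^n\mu.
$$
They therefore impose independent conditions on forms of degree $b=\ell$. In
the rational case Corollary \ref{rational fibers} lets us take
$b=n(n+1)\leq\ell$ instead. In either case
$$
b+(b-2)(\ell+n)\leq b(\ell+n)\leq2b\ell,
$$
and Theorem \ref{technical} gives the two bounds.
\end{proof}

\begin{corollary}\label{threefolds}
Every nondegenerate projective threefold with isolated singularities
satisfies $\reg X\leq d-e+2$.
\end{corollary}

\begin{proof}
We may assume that $e\geq2$. Niu and Park \cite[Proposition 4.1]{NP} show
that, for a general projection of any threefold to $\P^4$, the fibers
supported in the smooth locus have degree at most $4$, and all but finitely
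many of them are $3$-regular. This condition on the center is constructible,
so it holds for the generic projection. Apply Theorem \ref{technical} with
$\ell=4$ and $b=2$.
\end{proof}

\subsection{A Problem}
Can $\mu$ be removed from Theorem \ref{main}, so that the constant depends
on $n$ alone for all varieties with rational singularities? Corollary
\ref{rational fibers} bounds the degrees of the generators of $\pi_*\O_X$ in
terms of $n$, and the multiplicity enters only through their number.
Proposition \ref{finite} makes this number irrelevant over a finite set. We
do not know a substitute for it along a locus of positive dimension.

\end{document}
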